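\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\HH{{\mathbb H}}
\def\SG{{\mathfrak S}}
\def\mm{{\mathfrak m}}
\def\M{{\bf M}}
\def\Sym{{\bf Sym}}
\def\WQSym{{\bf WQSym}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cI{{\mathcal I}}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The hit problem for quasi-shuffle algebras]
{The hit problem for quasi-shuffle algebras\\ and deformed diagonal harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The derivations of a commutative algebra act on its quasi-shuffle algebra,
where they commute with the word quasi-symmetric functions. Finding generators
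for this action leads, for quasi-symmetric functions, to Wood's rational hit
problem, and more generally to the $q$-deformed harmonics of Hivert--Thi\'ery
and Bergeron--Borie--Thi\'ery. We prove the conjecture of Bergeron, Borie and
Thi\'ery for the symmetric group and two sets of variables: unless $q=-k/l$
with integers $1\le k\le n$ and $l\ge1$, the deformed diagonal harmonics have
the same bigraded character as the classical ones, and hence dimension
$(n+1)^{n-1}$. For one set of variables, the method is elementary. It proves
the conjectures of Wood and of Hivert and Thi\'ery, as well as their extension
to all the groups $G(m,p,n)$.
\end{abstract}

\maketitle

\section{Introduction}

Quasi-shuffle algebras go back to Cartier \cite{Car}, and owe much of their
popularity to multiple zeta values and quasi-symmetric functions \cite{Hof}.
Novelli, Patras and Thibon \cite{NPT} have shown that they obey a nonlinear
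Schur--Weyl duality. Linear maps of vector spaces are replaced by morphisms of
commutative algebras, and permutations by surjections, which span the algebra
$\WQSym$. In the classical theory, once the commutant is known, the next task is
to find the highest weight vectors of the tensor powers, since these carry the
representations of the commutant.

The present article takes up this second task. For the algebra $QSym$ of
quasi-symmetric functions, it amounts to computing the quotient of
$x_1\cdots x_n\C[x_1,\dots,x_n]$ by the images of the vector fields
$\sum_ix_i^{k+1}\partial_i$, $k\ge1$. This is the rational hit problem of Wood
\cite{W1,W2}, who conjectured that the quotient is the regular representation
of $\SG_n$. Hivert and Thi\'ery \cite{HT} placed the problem in a family
depending on a parameter $q$, with the coinvariant algebra at $q=0$ and Wood's
quotient at $q=1$. They conjectured that the graded character is constant
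outside an explicit set of negative rational numbers; see \cite{BGW,DM} for
partial results. Bergeron, Borie and Thi\'ery \cite{BBT} extended the conjecture
to several sets of variables and to the groups $G(m,p,n)$. With two sets of
variables, it predicts that Haiman's theorem on diagonal harmonics \cite{H2}
survives the deformation.

Our main result, Theorem~\ref{two}, proves this prediction. It holds for a
formal parameter, and also for every complex $q$ which is not of the form $-k/l$
with $1\le k\le n$, $l\ge1$. This includes the values $q=1,\frac12,\frac13,\dots$
that come from quasi-shuffle algebras. On the way, we give a short proof of the
conjectures of Wood and Hivert--Thi\'ery (Theorem~\ref{one}), and we settle the
case of one set of variables for all $G(m,p,n)$ (Theorem~\ref{gmpn}). For three
or more sets of variables, we prove only that the quotient vanishes above degree
$\binom n2$; the conjecture is not settled there.

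The closest earlier work belongs to Gelfand--Fuchs theory. Feigin and Fuchs
\cite{FF} studied the homology of vector fields on the line with coefficients
in tensor products of density modules, under non-resonance conditions. The
staircase monomials of Theorem~\ref{one} already occur in that theory (see also
\cite{FKK}). The dimension count of Theorem~\ref{one} thus overlaps with their
results, and we claim no priority over \cite{FF} for it. Our proof does not use
them, and is designed to extend to the plane.

The main idea is to conjugate the operators into divergence form. They then
become the last differential of a finite complex, whose terms do not depend on
$q$. For two sets of variables, this complex lives on the isospectral Hilbert
scheme. Haiman's vanishing theorem confines its hypercohomology to degrees
$\le0$, and an induction on the points lying at the origin confines it to degrees
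$\ge0$. The character is then an Euler characteristic.

\section{Derivations of quasi-shuffle algebras}

We work over $\C$. Let $A$ be a commutative algebra, not necessarily unital.
Its quasi-shuffle algebra $QS(A)$ is built on the vector space
$\bigoplus_nA^{\otimes n}$. The basis element $\M_u$ of $\WQSym$ attached to a
surjection $u:[n]\to[k]$ acts on tensors of length $n$ by
\begin{equation}
(a_1\otimes\cdots\otimes a_n)\M_u=b_1\otimes\cdots\otimes b_k,
\qquad b_i=\prod_{u(j)=i}a_j,
\end{equation}
and kills tensors of other lengths \cite{NPT}. A derivation $\delta$ of $A$ acts
on $A^{\otimes n}$ as the sum of its actions on the factors. By the Leibniz
rule, it commutes with each $\M_u$. The quotient of $QS(A)$ by the images of any
family of derivations is therefore a $\WQSym$-module.

For example, $QSym=QS(x\C[x])$, the monomial function $M_{i_1\dots i_n}$ being
$x^{i_1}\otimes\cdots\otimes x^{i_n}$. The derivations
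$\delta_k=x^{k+1}\frac{d}{dx}$ act by
\begin{equation}
\delta_kM_{i_1\dots i_n}=\sum_{j=1}^ni_j\,M_{i_1,\dots,i_j+k,\dots,i_n}.
\end{equation}
The elements of $\sum_{k\ge1}\delta_kQSym$ are said to be \emph{hit}. Thus
$M_{12}+M_{21}=\delta_1M_{11}$ is hit, and so is
\begin{equation}
M_{22}=\tfrac12\,\delta_1(M_{12}+M_{21})-\delta_2M_{11}.
\end{equation}

More generally, let $R$ be a polynomial ring in $r$ variables, $\mm$ the ideal
of polynomials without constant term, and $\theta$ the Euler derivation, which
multiplies a homogeneous polynomial by its degree. Set $R_n=R^{\otimes n}$. We
write $a^{(i)}$ for the copy of $a\in R$ in the $i$-th factor, and $\theta_i$ for
the Euler derivation of that factor.

\begin{definition}
For $q\in\C$ and $a\in\mm$, let
\begin{equation}
P_a=\sum_{i=1}^na^{(i)}(1+q\theta_i),\qquad
H_n(q)=R_n\Big/\sum_{a\in\mm}P_aR_n .
\end{equation}
We say that $q$ is admissible if $k+ql\ne0$ for all integers $1\le k\le n$ and
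$l\ge0$.
\end{definition}

The space $H_n(q)$ is an $\N^r$-graded $\SG_n$-module. Its graded dual is the
space of $q$-harmonics of \cite{HT,BBT}, and $H_n(0)$ is the coinvariant algebra
of $\SG_n$ in $r$ sets of variables. If $A=hR$, with $h$ homogeneous of degree
$m\ge1$, then $a\theta(hf)=ha(m+\theta)f$. Hence $H_n(1/m)$ is the quotient of
$A^{\otimes n}$ by the images of the derivations $a\theta$, $a\in\mm$. Wood's
problem is the case $r=m=1$.

Transcendental numbers are admissible, so our results cover a formal parameter
$q$. Some values must be excluded. For $r=1$, $n=2$ and $q=-1$, the polynomial
$x_1^2-x_2^2$ survives in $H_2(q)$, whereas $H_2(0)$ vanishes in degree $2$.

\section{A relation between derivations and products}

It will be convenient to give each factor its own weight. For
$w=(w_1,\dots,w_n)\in\C^n$ and $a\in R$, we set
\begin{equation}
\tau_i=w_i+q\theta_i,\qquad
Q_af=\sum_{i=1}^n\tau_i\big(a^{(i)}f\big),\qquad
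H_n(w;q)=R_n\Big/\sum_{a\in\mm}Q_aR_n .
\end{equation}
The pair $(w;q)$ is called \emph{admissible} if
\begin{equation}\label{adm}
\sum_{i\in I}w_i+ql\neq0\qquad
\text{for all nonempty $I\subseteq[n]$ and all integers $l\ge0$.}
\end{equation}
This property is inherited by subfamilies of $w$, and by $(w;0)$.

\begin{lemma}\label{conj}
If $q$ is admissible and $w=(1,\dots,1)$, then $T=\tau_1\cdots\tau_n$ induces an
isomorphism of graded $\SG_n$-modules from $H_n(q)$ to $H_n(w;q)$.
\end{lemma}

Indeed, $T$ commutes with $\SG_n$ and multiplies each monomial by a nonzero
scalar. Since $\tau_j$ commutes with $a^{(i)}$ for $j\ne i$, we have
$T\,a^{(i)}\tau_i=\tau_i\,a^{(i)}\,T$, whence $TP_a=Q_aT$.

What we have gained is that $Q_af$ depends only on the vector
$(a^{(1)}f,\dots,a^{(n)}f)$. Linear relations with \emph{polynomial}
coefficients among the vectors $(a^{(i)})_i$ can now be used. The first of them
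is a form of the Cayley--Hamilton identity.

\begin{lemma}\label{CH}
If $(w;q)$ is admissible and $E$ is a homogeneous ideal of $R_n$, then
\begin{equation}
\mm^{\otimes n}\cdot E\subseteq\sum_{a\in\mm}Q_aE .
\end{equation}
\end{lemma}

For example, with $r=1$, $n=2$ and $w=(1,1)$,
\begin{equation}
Q_x(x_1+x_2)-Q_{x^2}(1)=(2+2q)\,x_1x_2 .
\end{equation}

\begin{proof}
Let $b_1,\dots,b_n\in\mm$ and $f\in E$ be homogeneous, and set
$u=\prod_ib_i^{(i)}$. In $R_n\otimes R$, we can write
\begin{equation}
\prod_{i=1}^n\big(b_i^{(i)}\otimes1-1\otimes b_i\big)
=u\otimes1-\sum_su_s\otimes a_s,\qquad a_s\in\mm .
\end{equation}
The algebra map $g\otimes a\mapsto ga^{(j)}$ kills the $j$-th factor on the left,
so that $u=\sum_su_sa_s^{(j)}$ for every $j$. It follows that
\begin{equation}
\sum_sQ_{a_s}(u_sf)=\sum_j\tau_j(uf)=\Big(\sum_jw_j+q\deg(uf)\Big)uf,
\end{equation}
and the scalar is not zero.
\end{proof}

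For $c\in\N^n$, let $E_c=\mm^{c_1}\otimes\cdots\otimes\mm^{c_n}$, where
$\mm^0=R$. This ideal is stable under all the $Q_a$.

\begin{proposition}\label{span}
Let $(w;q)$ be admissible. Modulo $\sum_{a\in\mm}Q_aE_c$, the ideal $E_c$ is
spanned by the tensors of monomials $f_1\otimes\cdots\otimes f_n$ such that
\begin{equation}
c_j\le\deg f_j\le c_j+j-1\qquad(1\le j\le n).
\end{equation}
In particular, for any $r$, the space $H_n(w;q)$ vanishes above degree
$\binom n2$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Consider the filtration
\begin{equation}\label{filt}
F_0\subset F_1\subset\cdots\subset F_n=E_c,\qquad
F_i=E_{(c_1,\dots,c_i,\,c_{i+1}+1,\dots,c_n+1)} .
\end{equation}
By Lemma~\ref{CH}, $F_0\subseteq\sum_aQ_aE_c$. Moreover,
\begin{equation}
F_i/F_{i-1}\cong(\mm^{c_i}/\mm^{c_i+1})\otimes
E_{(c_1,\dots,c_{i-1},\,c_{i+1}+1,\dots,c_n+1)} .
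\end{equation}
For $a\in\mm$, the $i$-th term of $Q_a$ is zero on this quotient, and the other
terms form the operator $Q_a$ of the remaining $n-1$ factors. By induction,
$F_i/F_{i-1}$ is spanned, modulo the images of these operators, by tensors of
monomials with $\deg f_i=c_i$, with $\deg f_j\le c_j+j-1$ for $j<i$, and with
$\deg f_j\le(c_j+1)+(j-2)$ for $j>i$. All of them satisfy the required bounds.
\end{proof}

\section{A deformed Koszul complex}\label{complex}

Lower bounds require some control of the relations among the $Q_af$. Let $\Phi$
be the fraction field of $R_n$, and let $\Omega$ be the exterior algebra over
$\Phi$ on symbols $\eps_1,\dots,\eps_n$. The operators $\theta_i$ and $\tau_i$ act
on the coefficients. Since the $\tau_i$ commute, the $\C$-linear map
\begin{equation}
d=\sum_{i=1}^n\tau_i\,\frac{\partial}{\partial\eps_i}
\end{equation}
satisfies $d^2=0$. It preserves the multidegree of polynomial coefficients. When
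all the $w_i$ are equal, it commutes with $\SG_n$, which permutes the $\eps_i$
along with the factors of $R_n$. For $a\in R$, we put
\begin{equation}
[a]=\sum_ia^{(i)}\eps_i,\qquad D_a=\sum_ia^{(i)}\theta_i .
\end{equation}
Then $d(f[a])=Q_af$. As $[1]=\sum_i\eps_i$, we also have the homotopy formula
\begin{equation}\label{cartan}
d([1]\eta)+[1]\,d\eta=(\tau_1+\cdots+\tau_n)\,\eta\qquad(\eta\in\Omega).
\end{equation}

\begin{definition}
Let $O$ be a subring of $\Phi$ which contains $R_n$ and is stable under all the
derivations $D_a$. We denote by $L(O)$ the $O$-subalgebra of $\Omega$ generated by
the $[a]$ with $a\in R$, and by $K(O)$ the one generated by the $[a]$ with
$a\in\mm$.
\end{definition}

\begin{lemma}\label{stable}
Both $L(O)$ and $K(O)$ are stable under $d$.
\end{lemma}

\begin{proof}
Let $\omega=[a_1]\cdots[a_k]$, and let $\omega_j$ be the same product with $[a_j]$
omitted. From
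$\partial\omega/\partial\eps_i=\sum_j(-1)^{j-1}a_j^{(i)}\omega_j$ and the Leibniz
rule, we get
\begin{equation}
d(f\omega)=\sum_{j=1}^k(-1)^{j-1}
\big((Q_{a_j}f)\,\omega_j+qf\,D_{a_j}\omega_j\big).
\end{equation}
For $f\in O$, the element $Q_af=qD_af+(Q_a1)f$ lies in $O$. Finally, $D_a$ is a
derivation of $\Omega$ such that $D_a[b]=[a\,\theta(b)]$, and $a\,\theta(b)\in\mm$.
\end{proof}

This is the differential of Rinehart \cite{Ri} for the homology of a module of
vector fields. For us, the important point is that the spaces $L(O)$ and $K(O)$
do not depend on $(w;q)$. Only the differential does.

\section{One set of variables}

In this section and the next, $R=\C[x]$ and $R_n=\C[x_1,\dots,x_n]$. The
following remark will allow us to pass from dimensions to characters.

\begin{lemma}\label{semi}
Let $G$ be a finite group, and let $\varphi_q:U\to V$ be a morphism of graded
$G$-modules depending polynomially on $q$, the homogeneous components of $U$ and
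$V$ being finite-dimensional. Suppose that the cokernel of $\varphi_q$ has the
same finite dimension for all $q$ in a set $S\subseteq\C$ with countable
complement. Then these cokernels are isomorphic graded $G$-modules.
\end{lemma}

Indeed, on each isotypic component of each degree, $\varphi_q$ has its maximal
rank outside a finite set of values of $q$. Some $q_0\in S$ avoids all these
sets. Each graded multiplicity of the cokernel at $q\in S$ is at least the one at
$q_0$, and the total dimensions agree.

\begin{theorem}\label{one}
If $(w;q)$ is admissible, the monomials $x_1^{k_1}\cdots x_n^{k_n}$ with
$0\le k_j<j$ form a basis of $H_n(w;q)$. If $q$ is admissible, they form a basis
of $H_n(q)$, and $H_n(q)\cong H_n(0)$ as graded $\SG_n$-modules.
\end{theorem}

\begin{proof}
These $n!$ monomials span by Proposition~\ref{span}. To bound the dimension from
below, we examine $K(R_n)$. The elements $[x],\dots,[x^n]$ are linearly
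independent over $\Phi$, by Vandermonde's formula. If $\sigma_j$ is the $j$-th
elementary symmetric polynomial, then
\begin{equation}
\sum_{j=0}^n(-1)^j\sigma_j\,[x^{k-j}]=0\qquad(k>n).
\end{equation}
Hence $K(R_n)$ is the exterior algebra over $R_n$ on $[x],\dots,[x^n]$. Its
homology in exterior degree zero is $H_n(w;q)$.

For $q=0$, it is the Koszul complex of the $n$ polynomials $\sum_iw_ix_i^k$,
$1\le k\le n$. These have a finite-dimensional quotient by
Proposition~\ref{span}, so they form a regular sequence. The complex is thus exact
in positive exterior degrees, and $H_n(w;0)$ has Hilbert series
\begin{equation}
[n]_t!=\prod_{k=1}^n\frac{1-t^k}{1-t}.
\end{equation}
Now fix a polynomial degree. We have a finite-dimensional complex whose
differential is polynomial in $q$. Exactness in positive exterior degrees
persists for all but finitely many $q$. For those $q$, the Euler characteristic
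shows that $H_n(w;q)$ and $H_n(w;0)$ have the same dimension in the chosen
degree. For the remaining $q$, the rank of $d$ can only drop. Therefore
$\dim H_n(w;q)\ge n!$ for every $q$, which proves the first assertion. The
second follows from Lemmas~\ref{conj} and~\ref{semi}.
\end{proof}

The freedom in the weights gives access to the other reflection groups of
\cite{BBT}. For $p$ dividing $m$, let
\begin{equation}
H_{m,p,n}(q)=R_n\Big/\Big((x_1\cdots x_n)^{m/p}R_n+\sum_{k\ge1}P_{x^{mk}}R_n\Big).
\end{equation}
At $q=0$, this is the coinvariant algebra of $G(m,p,n)$.

\begin{theorem}\label{gmpn}
If $q$ is admissible, then $H_{m,p,n}(q)\cong H_{m,p,n}(0)$ as graded
$G(m,p,n)$-modules.
\end{theorem}

\begin{proof}
By Lemma~\ref{semi}, it is enough to show that the dimension is $m^nn!/p$. The
map $T$ preserves monomial ideals, so we may replace each $P_a$ by $Q_a$.

Write $z_i=x_i^m$, and decompose $R_n$ as the sum of the spaces $x^\rho\C[z]$,
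with $\rho\in\{0,\dots,m-1\}^n$. On such a summand, $Q_{x^{mk}}$ acts as the
operator $Q_{z^k}$ for the admissible parameters
$(1+q\rho_1,\dots,1+q\rho_n;\,qm)$. The multiples of $(x_1\cdots x_n)^{m/p}$
correspond to the multiples of $\prod z_i$, where $i$ runs over the indices such
that $\rho_i<m/p$. Let $s(\rho)$ be the number of these indices. After
renumbering the variables, this ideal is the term $F_{n-s(\rho)}$ of
(\ref{filt}), for $c=0$.

The proof of Proposition~\ref{span} shows that each of the $n$ layers of
(\ref{filt}) contributes at most $(n-1)!$ to the dimension of the quotient. By
Theorem~\ref{one}, each contributes exactly $(n-1)!$. Hence
\begin{equation}
\dim H_{m,p,n}(q)=(n-1)!\sum_\rho s(\rho)
=(n-1)!\cdot n\cdot\frac mp\cdot m^{n-1},
\end{equation}
as required.
\end{proof}

\section{The case of quasi-symmetric functions}

Let us translate Theorem~\ref{one} at $q=1$. We write $\overline{QSym}$ for the
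quotient of $QSym$ by its hit elements.

\begin{corollary}\label{qsym}
The $M_{i_1\dots i_n}$ such that $1\le i_j\le j$ for all $j$ form a basis of
$\overline{QSym}$. The component of length $n$ is the regular representation of
$\SG_n$, graded as the coinvariant algebra with degrees shifted by $n$.
\end{corollary}

On the dual algebra $\Sym$ of noncommutative symmetric functions, the transpose
of $\delta_k$ is the derivation sending $S_j$ to $(j-k)S_{j-k}$ for $j>k$, and
to zero otherwise. These derivations generate the automorphisms
\begin{equation}
\sum_jS_jx^j\longmapsto\sum_jS_j\,\phi(x)^j,\qquad \phi(x)\in x+x^2\C[[x]].
\end{equation}
The invariants of this group form the graded dual of $\overline{QSym}$. Their
Hilbert series by length and weight is therefore $\sum_nz^nt^n[n]_t!$. In length
$2$, for example, a basis is given by $S_1^2$ and $S_1S_2-S_2S_1$.

We can also compute the ranks of the quasi-Eulerian idempotents $e_k$ of
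\cite{NPT}. They are defined by $\Psi^N=\sum_kN^ke_k$, where $\Psi^N$ is the
$N$-th convolution power of the identity. On tensors of length $j$, the identity
permutation has coefficient $\binom{N+j-1}{j}$ in $\Psi^N$. The other
permutations have trace zero in the regular representation, and the remaining
surjections lower the length. The trace of $\Psi^N$ on the part of length $\le n$
of $\overline{QSym}$ is thus
\begin{equation}
\sum_{j=0}^nN(N+1)\cdots(N+j-1).
\end{equation}
Consequently, the rank of $e_k$ on this space is the number of permutations of
size at most $n$ having $k$ cycles.

Finally, classical Schur--Weyl duality turns Corollary~\ref{qsym} into a
statement about Demailly's invariant jet differentials \cite{De}. Let $V$ be a
finite-dimensional vector space. Denote by $E_{k,m}(V)$ the space of polynomials
in $f'(0),\dots,f^{(k)}(0)$, for $f$ a formal curve in $V$ through the origin,
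which are invariant under all $f\mapsto f\circ\phi$ and have weight $m$. Here
$f^{(j)}(0)$ has weight $j$.

\begin{corollary}
For $k\ge m$, the multiplicity of the Schur module $S_\lambda V^*$ in
$E_{k,m}(V)$ is the number of standard tableaux of shape $\lambda$ and major
index $m-|\lambda|$.
\end{corollary}

Indeed, for $k\ge m$ the bound on the order is automatic. With $A=x\C[x]$, the
polynomials of degree $n$ form the space
$((V^*)^{\otimes n}\otimes(A^*)^{\otimes n})^{\SG_n}$, where $A^*$ is the graded
dual. The invariant ones are those killed by the transposes of the $\delta_j$,
so they form $((V^*)^{\otimes n}\otimes H_n(1)^*)^{\SG_n}$. The graded
multiplicities of the coinvariant algebra count standard tableaux by major index
\cite{St}, whence the result. It is the analogue for reparametrizations of the
Schmidt--Kolchin conjecture, proved by Etesse \cite{Et}, in which $f$ is
multiplied by a scalar series.

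\section{The complexes on the isospectral Hilbert scheme}

From now on $R=\C[x,y]$, so that $R_n$ is the ring of functions of $n$ points
$p_1,\dots,p_n$ of the plane. The $R_n$-module generated by the $[a]$ is no longer
free. It becomes locally free on a suitable modification of $\C^{2n}$, which we
now recall.

The isospectral Hilbert scheme $X=X_n$ is the reduced scheme of tuples
$(\mathfrak a,p_1,\dots,p_n)$, where $\mathfrak a\subset R$ is an ideal of
colength $n$ whose support, counted with multiplicities, is $p_1+\cdots+p_n$. It
carries the tautological bundle of algebras $B$, with fibre $R/\mathfrak a$. Let
$Z\subset X$ be the closed subset where all the $p_i$ are $0$. We shall use the
following results.

\begin{itemize}
\item[(H1)] The scheme $X$ is irreducible and Cohen--Macaulay of dimension $2n$.
It is the blow-up of $\C^{2n}$ along the ideal generated by the alternating
polynomials \cite[\S3]{H1}.
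\item[(H2)] The subset $Z$ has dimension $n-1$ \cite{Br}.
\item[(H3)] Let $[n]=J\sqcup I$. Over the open set where $p_j\ne p_i$ for all
$j\in J$ and $i\in I$, the scheme $X$ is isomorphic to $X_J\times X_I$, by
taking the union of the two subschemes \cite[\S3.3]{H1}. There,
$B=B_J\oplus B_I$.
\item[(H4)] For all $l\ge0$, we have $H^i(X,B^{\otimes l})=0$ for $i>0$, and the
natural map $R_n\otimes R^{\otimes l}\to H^0(X,B^{\otimes l})$ is surjective
\cite[Theorem 2.1]{H2}.
\end{itemize}
Here and below, a subscript $J$ denotes the object built on the points labelled
by $J$, with their weights $w_j$. For $J=\emptyset$, the scheme is a point and the
complexes are $\C$ in degree zero.

The function field of $X$ is $\Phi$. Each derivation $D_a$ commutes with $\SG_n$,
so it preserves the ideal that is blown up in (H1). For $g,h$ in this ideal,
\begin{equation}
D_a\Big(\frac hg\Big)=\frac{D_ah}{g}-\frac hg\,\frac{D_ag}{g},
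\end{equation}
which shows that $D_a$ preserves $\cO_X$. Applying Section~\ref{complex} to the
rings $\cO_X(U)$, for $U$ affine and open, we obtain two complexes
$\cK\subseteq\cL$ of coherent sheaves, with a $\C$-linear differential. We denote
by $\cK_k$ and $\cL_k$ their terms of exterior degree $k$, for $0\le k\le n$.

At the generic point, evaluation at $p_1,\dots,p_n$ identifies $B$ with $\Phi^n$,
and sends the class of $a$ to $[a]$. Since $B$ is locally free and $X$ is
integral, this gives
\begin{equation}
\cL_k=\Lambda^kB,\qquad \cK_1=\mm B=xB+yB .
\end{equation}

\begin{lemma}\label{terms}
The sheaves $\cL_k$ and $\cK_k$ have no higher cohomology, and $H^0(X,\cK_1)$ is
generated over $R_n$ by the $[a]$, $a\in\mm$. Moreover, for $n\ge1$,
\begin{equation}\label{depth}
H^i_Z(X,\cL_k)=0\quad(i\le n),\qquad H^i_Z(X,\cK_k)=0\quad(i\le n-1).
\end{equation}
\end{lemma}

\begin{proof}
The bundle $\cL_k$ is a direct summand of $B^{\otimes k}$, so it has no higher
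cohomology. By (H1) and (H2), $Z$ has codimension $n+1$ in a Cohen--Macaulay
variety. Hence $H^i_Z$ vanishes for $i\le n$ on every vector bundle. This settles
the case of $\cL_k$.

The sheaf $B$ is the direct image of the structure sheaf of the universal
subscheme $Y\subset X\times\C^2$. The projection $Y\to\C^2$ commutes with the
translations of the plane, so it is a trivial fibration. Thus $x,y$ is a regular
sequence on $B$. The quotient $B/\mm B$ is generated by $[1]$, so it is
$\cO_X/\cI$ for an ideal sheaf $\cI$, and we have an exact sequence
\begin{equation}\label{kos}
0\to B\to B\oplus B\xrightarrow{(x,y)}B\to\cO_X/\cI\to0 .
\end{equation}
As $H^1(X,B)=0$, we get $H^0(X,\cK_1)=xH^0(X,B)+yH^0(X,B)$. The assertion on its
generators follows from (H4).

Tensor (\ref{kos}) with $B^{\otimes l}$. By (H4), the sheaf
$B^{\otimes l}/\cI B^{\otimes l}$ has no higher cohomology, and its global
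sections are spanned over $R_n$ by the images of the tensors
$[a_0]\otimes[a_1]\otimes\cdots\otimes[a_l]$. Those with $a_0\in\mm$ have image
zero, so we may take $a_0=1$. In other words, every global section lifts to
$B^{\otimes l}$. Consequently,
\begin{equation}\label{Ivan}
H^i(X,\cI\otimes B^{\otimes l})=0\qquad(i>0).
\end{equation}
The same resolution, which has length two, shows that $H^i_Z$ vanishes on
$B^{\otimes l}/\cI B^{\otimes l}$ for $i\le n-2$. Therefore
\begin{equation}\label{Idepth}
H^i_Z(X,\cI\otimes B^{\otimes l})=0\qquad(i\le n-1).
\end{equation}

Let $B'=B/\cO_X[1]$. It is a direct summand of $B$, because the trace of $1$ is
$n$. Locally, $B$ has a basis $[1],[a_1],\dots,[a_{n-1}]$ with $a_j\in\mm$. If $N$
is the span of the $[a_j]$, then $\cK_1=\cI[1]\oplus N$, and so
$\cK_k=(\cI[1]\wedge\Lambda^{k-1}N)\oplus\Lambda^kN$. Globally, this is an exact
sequence
\begin{equation}
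0\to\cI\otimes\Lambda^{k-1}B'\to\cK_k\to\Lambda^kB'\to0 .
\end{equation}
Each $\Lambda^lB'$ is a direct summand of $B^{\otimes l}$. The remaining
assertions now follow from (H4), (\ref{Ivan}) and (\ref{Idepth}).
\end{proof}

\section{The deformed diagonal coinvariants}

We can now prove the main result.

\begin{theorem}\label{two}
Let $R=\C[x,y]$. If $q$ is admissible, then $H_n(q)$ is isomorphic, as a bigraded
$\SG_n$-module, to the diagonal coinvariant algebra $H_n(0)$. More generally, for
every admissible pair $(w;q)$, the space $H_n(w;q)$ has the same bigraded Hilbert
series as $H_n(0)$.
\end{theorem}

By Haiman's theorem \cite{H2}, the dimension is therefore $(n+1)^{n-1}$, and the
bigraded Frobenius characteristic of $H_n(q)$ is the image of the $n$-th
elementary symmetric function under the operator $\nabla$. For instance, the
quotient of $QS(x\C[x,y])$ by the images of the derivations $a\theta$,
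$a\in\mm$, has dimension $(n+1)^{n-1}$ in length $n$. Parking functions play for
it the role that permutations play for $QSym$.

We fix an admissible pair $(w;q)$. We place $\cK_k$ and $\cL_k$ in cohomological
degree $-k$, and write $\HH$ for hypercohomology in the Zariski topology. For a
locally closed subset $S$, the hypercohomology with supports $\HH_S$ can be
computed in any open set containing $S$ as a closed subset. These constructions
and their long exact sequences apply to arbitrary complexes of abelian sheaves,
so it does not matter that $d$ is not $\cO_X$-linear.

Both complexes lie in degrees $-n,\dots,0$. Hence (\ref{depth}) implies, for
$n\ge1$,
\begin{equation}\label{origin}
\HH^i_Z(X,\cL)=0\quad(i\le0),\qquad \HH^i_Z(X,\cK)=0\quad(i<0).
\end{equation}
The second statement also holds for $n=0$.

We next stratify $X$ according to the points lying at the origin. For
$J\subseteq[n]$, with complement $I$, let
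\begin{equation}
S_J=\{p_j=0\text{ for }j\in J,\quad p_i\ne0\text{ for }i\in I\}.
\end{equation}
Thus $S_{[n]}=Z$. We write $X^\circ$ for the open stratum $S_\emptyset$.

\begin{lemma}\label{kun}
There are isomorphisms of graded vector spaces
\begin{equation}
\begin{split}
\HH_{S_J}(X,\cL)&\cong\HH_{Z_J}(X_J,\cL_J)\otimes\HH(X_I^\circ,\cL_I),\\
\HH_{S_J}(X,\cK)&\cong\HH_{Z_J}(X_J,\cK_J)\otimes\HH(X_I^\circ,\cL_I).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $U\subset X$ be the open set where $p_i\ne0$ and $p_i\ne p_j$ for all
$i\in I$, $j\in J$. By (H3), it is also an open subset of $X_J\times X_I^\circ$,
and it contains $S_J=Z_J\times X_I^\circ$ as a closed subset. On $U$ we have
$B=B_J\oplus B_I$. We also have $\mm B=\mm B_J\oplus B_I$, because the points
labelled by $I$ avoid the origin. Hence
\begin{equation}
\cL=\cL_J\boxtimes\cL_I,\qquad \cK=\cK_J\boxtimes\cL_I\qquad\text{on }U,
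\end{equation}
and $d=d_J+d_I$ is the differential of the tensor product. The right-hand sides
are defined on all of $X_J\times X_I^\circ$, and by excision we may compute there.

Over a product of two affine open sets, the sections of an external product form
the tensor product of the complexes of sections. Using finite affine covers of
the two factors, we see that the hypercohomology of $V\times X_I^\circ$, for $V$
open in $X_J$, is computed by the tensor product of the two \v Cech complexes. We
apply this to $V=X_J$ and to $V=X_J\setminus Z_J$, and take the cone of the
restriction map. The K\"unneth formula for complexes of vector spaces gives the
Lemma.
\end{proof}

The subsets where at least $s$ of the points are at the origin form a decreasing
chain of closed sets. The difference of two consecutive ones is the disjoint
union of the $S_J$ with $|J|=s$, each being open and closed in it. By the long
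exact sequences of supports, $\HH^i(X,-)$ vanishes as soon as $\HH^i_{S_J}(X,-)$
vanishes for all $J$. Likewise, $\HH^i_{X\setminus X^\circ}(X,-)$ vanishes as soon
as $\HH^i_{S_J}(X,-)$ vanishes for all nonempty $J$.

The next lemma is the step where admissibility is needed.

\begin{lemma}\label{open}
We have $\HH^i(X^\circ,\cL)=0$ for $i<0$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. By Lemma~\ref{terms},
$\HH(X,\cL)$ is the cohomology of the complex of global sections, which is
$L(R_n)$ by (H4). On its part of polynomial degree $l$, the right-hand side of
(\ref{cartan}) is multiplication by $\sum_iw_i+ql\ne0$. Thus $\HH(X,\cL)=0$.

Let $J$ be nonempty. By (\ref{origin}), $\HH_{Z_J}(X_J,\cL_J)$ lies in degrees
$\ge1$. By induction, $\HH(X_I^\circ,\cL_I)$ lies in degrees $\ge0$.
Lemma~\ref{kun} then shows that $\HH_{S_J}(X,\cL)$ lies in degrees $\ge1$, and the
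same follows for $\HH_{X\setminus X^\circ}(X,\cL)$. For $i<0$, both outer terms of
the exact sequence
\begin{equation}
\HH^i(X,\cL)\to\HH^i(X^\circ,\cL)\to\HH^{i+1}_{X\setminus X^\circ}(X,\cL)
\end{equation}
are therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
By (\ref{origin}) and Lemmas~\ref{kun} and~\ref{open}, $\HH_{S_J}(X,\cK)$ lies in
degrees $\ge0$ for every $J$. Hence $\HH^i(X,\cK)=0$ for $i<0$.

On the other hand, by Lemma~\ref{terms}, $\HH(X,\cK)$ is computed by the complex
of the spaces $C_k=H^0(X,\cK_k)$. We have $C_0=R_n$, and $C_1$ is spanned by the
$f[a]$ with $f\in R_n$ and $a\in\mm$. Since $d(f[a])=Q_af$, we have shown that
\begin{equation}
0\to C_n\xrightarrow{d}\cdots\xrightarrow{d}C_1\xrightarrow{d}C_0
\to H_n(w;q)\to0
\end{equation}
is exact.

The sheaves $\cK_k$ are stable under $\SG_n$ and under the scalings of $x$ and
$y$. Each $C_k$ is thus a bigraded $\SG_n$-submodule of $L(R_n)$,
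finite-dimensional in each bidegree. It does not depend on $(w;q)$. The bigraded
Hilbert series of $H_n(w;q)$ is the alternating sum of those of the $C_k$, so it
is the same for all admissible pairs, and one of these pairs is
$(1,\dots,1;0)$.

When $w=(1,\dots,1)$, the differential commutes with $\SG_n$, and the same
argument applies to bigraded characters. Together with Lemma~\ref{conj}, this
proves the Theorem.
\end{proof}

\end{document}
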